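\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\sym}{{\rm Sym}}
\newcommand{\map}{{\rm Map}}
\newcommand{\rok}{h^{\rm Rok}}
\numberwithin{equation}{section}

\begin{document}
\title[Ergodic measures, Rokhlin entropy and sofic pressure]
{Ergodic measures and Rokhlin entropy in the variational principle for sofic pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the supremum in the variational principle for sofic topological pressure can be restricted to ergodic measures when the sofic approximation is homogeneous. Every sofic group has such an approximation, every approximation by finite quotients is one, and for subshifts we find the exact condition. We also prove that sofic entropy cannot be replaced by Rokhlin entropy in this principle: every nonabelian free group of finite rank has a free mixing action with zero sofic entropy and infinite Rokhlin entropy.
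\end{abstract}
\maketitle

\section{Introduction}

The classical variational principle expresses the topological pressure of a continuous function $f$ as the supremum of entropy plus the integral of $f$. The supremum may be taken over ergodic measures \cite[Chapter 9]{Walters}. For free ergodic actions of amenable groups, the entropy in it equals the \emph{Rokhlin entropy} $\rok$, which is the infimum of the Shannon entropies of countable generating partitions \cite{STD}.

Bowen \cite{BowenSofic} extended measure entropy to actions of sofic groups, and Kerr and Li \cite{KerrLi} proved the variational principle for entropy in that setting. Chung \cite{Chung} introduced sofic topological pressure and proved that
\begin{equation}\label{E-Chung}
P_\Sigma(f,X,G)=\sup\Big\{h_{\Sigma,\mu}(X,G)+\int_X f\,d\mu:\mu\in M_G(X)\Big\}
\end{equation}
for every sofic approximation sequence $\Sigma$ of $G$, every continuous action on a compact metrizable space $X$ and every $f\in C(X)$. There are now local versions \cite{Zhang,ZhouChen}, a version for entropy of locally compact groups \cite{BowenLC}, a version for random sofic approximations \cite{Shriver}, and a Lanford--Ruelle theorem \cite{BM}. Both sides of \eqref{E-Chung} can depend on $\Sigma$, even when they are positive \cite{ABL}.

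The two classical features above are missing from \eqref{E-Chung}. The usual reduction to ergodic measures rests on the ergodic decomposition formula, which fails for sofic entropy \cite[Section 6.1]{BowenSurvey}. (Expander approximations are an easy exception, since they give nonergodic measures entropy $-\infty$; see \cite{Shriver}.) Rokhlin entropy is an upper bound for sofic entropy. Whether the two agree for free ergodic actions whose sofic entropy is not $-\infty$ is posed as an open problem in \cite[Section 1]{Seward} and \cite[Section 10]{BowenICM}.

In this paper we recover the first feature and show that the second is lost. In Section 2 we define \emph{homogeneous} and \emph{weakly homogeneous} sofic approximations. Roughly, these are the ones in which every almost invariant subset carries its proportional share of the pressure. In Section 3 we prove the following strengthening of \eqref{E-Chung}, where $M^e_G(X)$ is the set of ergodic members of $M_G(X)$.

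\begin{theorem}\label{T-ergodic}
Let a countably infinite sofic group $G$ act continuously on a compact metrizable space $X$, and let $f\in C(X)$.
\begin{enumerate}
\item[(i)] If $\Sigma$ is homogeneous, then
\begin{equation}\label{E-ergodic}
P_\Sigma(f,X,G)=\sup\Big\{h_{\Sigma,\nu}(X,G)+\int_X f\,d\nu:\nu\in M^e_G(X)\Big\}.
\end{equation}
Moreover, if $\mu=\int\nu\,d\tau(\nu)$ is the ergodic decomposition of a measure with $h_{\Sigma,\mu}(X,G)\neq-\infty$, then $h_{\Sigma,\nu}(X,G)\geq0$ for $\tau$-almost every $\nu$, and
$$h_{\Sigma,\mu}(X,G)\leq\int h_{\Sigma,\nu}(X,G)\,d\tau(\nu).$$
\item[(ii)] With $\Sigma$ ranging over all sofic approximation sequences of $G$,
$$\sup_\Sigma P_\Sigma(f,X,G)=\sup\Big\{\sup_\Sigma h_{\Sigma,\nu}(X,G)+\int_X f\,d\nu:\nu\in M^e_G(X)\Big\}.$$
\end{enumerate}
\end{theorem}

In Section 4 we show that the hypothesis in (i) is widely satisfied and cannot be dropped.

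\begin{theorem}\label{T-scope}
Let $G$ be a countably infinite sofic group.
\begin{enumerate}
\item[(i)] $G$ has a homogeneous sofic approximation sequence.
\item[(ii)] Every sofic approximation sequence given by the translation actions on finite quotient groups $G/N_i$ is homogeneous.
\item[(iii)] $\Sigma$ is weakly homogeneous if and only if \eqref{E-ergodic} holds for every subsequence of $\Sigma$, every subshift $X$ over a finite alphabet and every $f\in C(X)$.
\end{enumerate}
\end{theorem}

In Section 5 we answer the question on Rokhlin entropy in the negative.

\begin{theorem}\label{T-Rokhlin}
Let $G$ be a free group of finite rank $r\geq2$, and let $a,b$ be two members of a free basis. Let $\Sigma$ be given by finite quotients $G/N_i$ such that every subgroup of finite index contains $N_i$ for all large $i$. Let $K$ be a nontrivial finite group or a countable product of such groups, and put
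$$X_K=\{x\in K^G: x_g=x_{ga}x_{gb}\mbox{ for all }g\in G\}.$$
\begin{enumerate}
\item[(i)] $h_{\Sigma,\mu}(X_K,G)=0$ for every $\mu\in M_G(X_K)$. Hence $P_\Sigma(f,X_K,G)=\max_\mu\int f\,d\mu$ for every $f\in C(X_K)$.
\item[(ii)] There is a mixing, essentially free $m_K\in M_G(X_K)$ with $\rok(m_K)\geq10^{-8}$.
\item[(iii)] If $K=\prod_{p\geq5}SL_2({\mathbb F}_p)$, with $p$ prime, then $\rok(m_K)=\infty$.
\end{enumerate}
\end{theorem}

Thus \eqref{E-Chung} and \eqref{E-ergodic} become false when Rokhlin entropy is substituted for sofic entropy, even if one keeps only free ergodic measures with nonnegative sofic entropy. This already happens for $K=\Zb/2\Zb$, where $X_K$ is the analogue of Ledrappier's three-dot subshift \cite{Ledrappier}. We prove the failure only for free groups; see the questions at the end.

The lower bound in Theorem \ref{T-Rokhlin} does not come from counting models. Its main tool is the functional behind Bowen's $f$-invariant \cite{BowenF,BowenMarkov}. The idea of playing an equation that can be solved one height at a time against expansion is taken from the recent counterexample to fixed price \cite{OpenAI}, whose lower bound on cost is proved by other means. The proof was also guided by the potential barrier picture from the theory of spatially coupled codes \cite{KRU}.

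We end the Introduction by fixing notation. The group $G$ is always countably infinite, $[d]=\{1,\dots,d\}$, $\mu(f)=\int f\,d\mu$, and $\log0=\sup\emptyset=-\infty$. A \emph{sofic approximation sequence} is a sequence $\Sigma=\{\sigma_i:G\to\sym(d_i)\}$ with the following property. For all $s,t\in G$, all but $o(d_i)$ points $v$ satisfy $\sigma_{i,s}\sigma_{i,t}v=\sigma_{i,st}v$, and also $\sigma_{i,s}v\neq\sigma_{i,t}v$ if $s\neq t$. We may assume that $\sigma_{i,e}$ is the identity.

For a compatible metric $\rho$ on $X$, let $\map(\rho,F,\delta,\sigma)$ be the set of $\varphi:[d]\to X$ with $\frac1d\sum_v\rho(s\varphi(v),\varphi(\sigma_sv))^2<\delta^2$ for all $s\in F$. Then
$$P_\Sigma(f,X,G)=\sup_{\varepsilon>0}\inf_{F,\delta}\limsup_{i\to\infty}\frac1{d_i}\log\sup_{\mathcal E}\sum_{\varphi\in\mathcal E}\exp\Big(\sum_{v=1}^{d_i}f(\varphi(v))\Big),$$
where $F\subset G$ is finite and $\mathcal E$ runs over the subsets of $\map(\rho,F,\delta,\sigma_i)$ that are $\varepsilon$-separated for $\max_v\rho(\varphi(v),\varphi'(v))$.

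\section{Homogeneous Sofic Approximations}

In this section we define homogeneity and express the entropy of an ergodic measure through finite partition functions.

Let $C=\prod_{n\geq1}C_n$ be a product of nonempty finite sets, and let $\pi_k:C\to C_1\times\dots\times C_k$ be the projection. The group acts on $Y=C^G$ by $(sy)_t=y_{s^{-1}t}$. Given $\sigma:G\to\sym(d)$, $z\in C^d$ and $v\in[d]$, define $z^v\in Y$ by $(z^v)_t=z(\sigma_t^{-1}v)$, and put $\zeta_z=\frac1d\sum_v\delta_{z^v}$. For a locally constant function $\psi$ on $Y$ and $s\in G$, the sofic property gives
\begin{equation}\label{E-equivariant}
\big|\{v\in[d_i]:\psi(sz^v)\neq\psi(z^{\sigma_{i,s}v})\mbox{ for some }z\}\big|=o(d_i).
\end{equation}
For a weak* open set $\cO$ of probability measures on $Y$, let $\Omega(\cO,\sigma)=\{z\in C^d:\zeta_z\in\cO\}$. For $\mu\in M_G(Y)$ put
$$h^k_\Sigma(\mu)=\inf_{\cO\ni\mu}\limsup_{i\to\infty}\frac1{d_i}\log|\pi_k\Omega(\cO,\sigma_i)|.$$
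The symbolic description of sofic entropy (\cite{Austin}; see also \cite[Section 7.1]{BowenICM}) states that
\begin{equation}\label{E-symbolic}
h_{\Sigma,\mu}(Y,G)=\sup_k h^k_\Sigma(\mu).
\end{equation}
The functions $h^k_\Sigma$ are upper semicontinuous and increase with $k$. At a given $\mu$ they are either all $-\infty$ or all nonnegative.

\begin{definition}
A \emph{test} is a triple $T=(A,B,\psi)$, where $A,B$ are nonempty finite sets and $\psi$ is a rational valued locally constant function on $(A\times B)^G$. For $\sigma:G\to\sym(d)$ and $J\subset[d]$ put
$$L(T,\sigma,J)=\frac1d\log\sum_{y\in A^J}\max_z\,\exp\Big(\sum_{v\in J}\psi(z^v)\Big),$$
where $z$ runs over the elements of $(A\times B)^d$ whose $A$-component equals $y$ on $J$. We write
$$L(T,\sigma)=L(T,\sigma,[d]),\qquad p_\Sigma(T)=\limsup_{i\to\infty}L(T,\sigma_i),\qquad \bar p(T)=\sup_\Sigma p_\Sigma(T).$$
\end{definition}

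Up to relabelling there are countably many tests. With $c_T=\log|A|+\|\psi\|_\infty$ we have
\begin{equation}\label{E-bound}
|L(T,\sigma,J)|\leq c_T|J|/d.
\end{equation}
A set $J\subset[d]$ is \emph{$(F,\delta)$-invariant} if $|\sigma_sJ\triangle J|\leq\delta d$ for all $s\in F$. A sequence $J_i\subset[d_i]$ is \emph{almost invariant} if $|\sigma_{i,s}J_i\triangle J_i|=o(d_i)$ for every $s\in G$.

\begin{definition}
We call $\Sigma$ \emph{homogeneous} if
\begin{equation}\label{E-homogeneous}
L(T,\sigma_i,J_i)-\frac{|J_i|}{d_i}L(T,\sigma_i)\longrightarrow0
\end{equation}
for every test $T$ and every almost invariant sequence $(J_i)$. We call $\Sigma$ \emph{weakly homogeneous} if this holds for the tests with $|B|=1$.
\end{definition}

Both properties pass to subsequences, since an almost invariant sequence can be padded with empty sets.

\begin{lemma}\label{L-pieces}
Let $(J_i)$ and $(J'_i)$ be almost invariant sequences.
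\begin{enumerate}
\item[(i)] If $J_i\cap J_i'=\emptyset$ for all $i$, then for every test $T$,
$$L(T,\sigma_i,J_i\cup J'_i)=L(T,\sigma_i,J_i)+L(T,\sigma_i,J'_i)+o(1).$$
\item[(ii)] If $\liminf|J_i|/d_i>0$, there is a sofic approximation sequence $\{\sigma'_i\}$ such that $L(T,\sigma_i,J_i)=\frac{|J_i|}{d_i}L(T,\sigma'_i)+o(1)$ for every test $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
For all but $o(d_i)$ points $v\in J_i$, the value $\psi(z^v)$ depends only on $z|_{J_i}$. So changing $z$ outside $J_i$ changes $\sum_{v\in J_i}\psi(z^v)$ by $o(d_i)$, uniformly in $z$. The same holds for $J_i'$. Hence the maximum that occurs for $J_i\cup J_i'$ is the product of the two separate maxima up to a factor $e^{o(d_i)}$, which gives (i).

For (ii), extend the restriction of $\sigma_{i,s}$ to $J_i\cap\sigma_{i,s}^{-1}J_i$ to a permutation $\sigma'_{i,s}$ of $J_i$. For each $s$ the two maps differ at $o(|J_i|)$ points of $J_i$. Thus $\{\sigma_i'\}$ is a sofic approximation sequence, and the sums $\sum_{v\in J_i}\psi(z^v)$ formed with $\sigma_i$ and with $\sigma_i'$ differ by $o(d_i)$, uniformly in $z$.
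\end{proof}

Now fix $k$ and put $A=C_1\times\dots\times C_k$. Let $\Psi$ be the countable set of rational valued locally constant functions on $Y$. We regard each $\psi\in\Psi$ as a test, taking $B=C_{k+1}\times\dots\times C_n$ with $n$ large.

\begin{lemma}\label{L-dual}
Let $\nu\in M^e_G(Y)$. Then for every $\Sigma$,
\begin{equation}\label{E-dual}
h^k_\Sigma(\nu)=\inf_{\psi\in\Psi}\big(p_\Sigma(\psi)-\nu(\psi)\big).
\end{equation}
Furthermore,
\begin{equation}\label{E-dualmax}
\inf_{\psi\in\Psi}\big(\bar p(\psi)-\nu(\psi)\big)\leq\sup_\Sigma h^k_\Sigma(\nu).
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi\in\Psi$, $\eta>0$ and $\cO=\{\lambda:\lambda(\psi)>\nu(\psi)-\eta\}$. Each element of $\pi_k\Omega(\cO,\sigma)$ contributes at least $e^{d(\nu(\psi)-\eta)}$ to the sum defining $L(\psi,\sigma)$. This proves ``$\leq$'' in \eqref{E-dual}.

\textbf{Claim.} For every neighborhood $\cO$ of $\nu$, $\beta\in\Rb$ and $\eta>0$, there is $\psi\in\Psi$ with $\nu(\psi)>-\eta$ such that, for every $\Sigma$,
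$$p_\Sigma(\psi)\leq\max\Big\{\beta,\ \limsup_{i\to\infty}\frac1{d_i}\log|\pi_k\Omega(\cO,\sigma_i)|\Big\}.$$

We may assume that $\cO=\{\lambda:|\lambda(g_j)-\nu(g_j)|<\delta,\ 1\leq j\leq m\}$ with $g_j$ locally constant. Choose $t>0$ with $\log|A|-t\leq\beta$. The vector of least norm in the closed convex hull of the translates of $g_j$ in $L^2(\nu)$ is invariant, so by ergodicity it is the constant $\nu(g_j)$. Hence there are finite convex combinations $\bar g_j$ of translates of $g_j$ such that
$$\psi_0=-\frac{2t}{\delta}\sum_{j=1}^m|\bar g_j-\nu(g_j)|$$
satisfies $\nu(\psi_0)>-\eta/2$. Choose $\psi\in\Psi$ with $\psi_0-\eta/2\leq\psi\leq\psi_0$.

By \eqref{E-equivariant}, for large $i$ we have $|\zeta_z(\bar g_j)-\zeta_z(g_j)|<\delta/2$ for all $z$ and $j$. So $\zeta_z(\psi)\leq-t$ whenever $z\notin\Omega(\cO,\sigma_i)$. Since $\psi\leq0$, we get
$$e^{d_iL(\psi,\sigma_i)}\leq|\pi_k\Omega(\cO,\sigma_i)|+|A|^{d_i}e^{-td_i},$$
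and the Claim follows.

The Claim gives ``$\geq$'' in \eqref{E-dual} at once. For \eqref{E-dualmax}, suppose that $\beta+\eta$ is smaller than its left side. Let $\cO_1\supset\cO_2\supset\cdots$ be a neighborhood base at $\nu$. The function $\psi$ that the Claim provides for $\cO_n$ has $\bar p(\psi)>\beta$. So some sofic approximation sequence has arbitrarily late terms $\sigma$ with $|\pi_k\Omega(\cO_n,\sigma)|>e^{\beta d}$. Choosing one sufficiently late such term for each $n$, we obtain a sofic approximation sequence $\Sigma$ with $h^k_\Sigma(\nu)\geq\beta$.
\end{proof}

\section{The Variational Principle over Ergodic Measures}

This section is devoted to the proof of Theorem \ref{T-ergodic}. A model of a nonergodic measure cuts $[d_i]$ into almost invariant pieces. We first show that there are few ways to cut, and then count the models piece by piece.

\begin{lemma}\label{L-few}
For every $\eta>0$ there are a finite set $F\subset G$ and $\delta>0$ such that, for all large $i$, at most $e^{\eta d_i}$ subsets of $[d_i]$ are $(F,\delta)$-invariant.
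\end{lemma}

\begin{proof}
Let $0<\theta<1/6$. Choose $F$ with $(1-\theta)^{|F|}<\theta/2$ and put $\delta=\theta/|F|$. Write $\sigma=\sigma_i$ and $d=d_i$. For large $i$, the points $\sigma_sv$, $s\in F$, are distinct for all but $\theta d/2$ points $v$.

Form a random set $D$ by keeping each point independently with probability $\theta$. Let $D'$ be the set of $v$ such that $\sigma_sv\notin D$ for all $s\in F$. The expectation of $|D|+|D'|$ is at most $2\theta d$, so we can fix $D$ with $|D|+|D'|\leq2\theta d$. For $v\notin D'$ choose $s(v)\in F$ with $\sigma_{s(v)}v\in D$.

An $(F,\delta)$-invariant set $J$ differs in at most $3\theta d$ points from $\{v\notin D':\sigma_{s(v)}v\in J\}$, and the latter set is determined by $J\cap D$. So there are at most $2^{2\theta d}\sum_{j\leq3\theta d}\binom dj$ such sets $J$. This is at most $e^{\eta d}$ if $\theta$ is small.
\end{proof}

We keep the notation $Y$, $k$, $\Psi$ of Section 2.

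\begin{proposition}\label{P-count}
Let $q:\Psi\to\Rb$ be such that
\begin{equation}\label{E-q}
\limsup_{i\to\infty}\Big(L(\psi,\sigma_i,J_i)-\frac{|J_i|}{d_i}q(\psi)\Big)\leq0
\end{equation}
for every $\psi\in\Psi$ and every almost invariant sequence $(J_i)$. If $\mu\in M_G(Y)$ has ergodic decomposition $\int\nu\,d\tau(\nu)$, then
$$h^k_\Sigma(\mu)\leq\int\inf_{\psi\in\Psi}\big(q(\psi)-\nu(\psi)\big)\,d\tau(\nu).$$
\end{proposition}

\begin{proof}
By monotone convergence it suffices to fix $\psi_1,\dots,\psi_m\in\Psi$ and bound $h^k_\Sigma(\mu)$ by $I=\int\min_j(q(\psi_j)-\nu(\psi_j))\,d\tau(\nu)$. Let $E_j$ be the set of points of $Y$ at whose ergodic component the minimum is first attained at the index $j$. The sets $E_j$ form an invariant partition of $Y$, and
$$I=\sum_{j=1}^m\big(\mu(E_j)q(\psi_j)-\mu(1_{E_j}\psi_j)\big).$$

Let $\eta>0$. There are $F$ and $\delta$ such that, for all large $i$, all $j$ and all $(F,\delta)$-invariant $J\subset[d_i]$,
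\begin{equation}\label{E-uniform}
L(\psi_j,\sigma_i,J)\leq\frac{|J|}{d_i}q(\psi_j)+\eta.
\end{equation}
Otherwise, taking counterexamples for larger and larger $F$ and smaller and smaller $\delta$ would contradict \eqref{E-q}. We may assume that $F$ and $\delta$ also satisfy Lemma \ref{L-few}.

Approximate $(E_j)$ in $\mu$-measure by a clopen partition $(U_j)$, so closely that $\lambda=\mu$ satisfies, for all $j$ and all $s\in F$,
\begin{gather*}
\lambda(U_j\triangle s^{-1}U_j)<\delta/2,\qquad \lambda(U_j)q(\psi_j)<\mu(E_j)q(\psi_j)+\eta,\\
\lambda(1_{U_j}\psi_j)>\mu(1_{E_j}\psi_j)-\eta.
\end{gather*}
These conditions on $\lambda$ define a neighborhood $\cO$ of $\mu$. For $z\in\Omega(\cO,\sigma_i)$ put $J_j(z)=\{v:z^v\in U_j\}$. By \eqref{E-equivariant} and the first condition, these sets are $(F,\delta)$-invariant when $i$ is large. So at most $e^{m\eta d_i}$ partitions $(J_1,\dots,J_m)$ of $[d_i]$ arise.

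Fix one of them, and consider the $z$ that produce it. The third condition gives $\sum_{v\in J_j}\psi_j(z^v)\geq d_i(\mu(1_{E_j}\psi_j)-\eta)$. Hence the number of possible restrictions of $\pi_kz$ to $J_j$ is at most
$$\exp\big(d_i\,[L(\psi_j,\sigma_i,J_j)-\mu(1_{E_j}\psi_j)+\eta]\big).$$
By \eqref{E-uniform} and the second condition, this is at most
$$\exp\big(d_i\,[\mu(E_j)q(\psi_j)-\mu(1_{E_j}\psi_j)+3\eta]\big).$$
Multiplying over $j$ and summing over the partitions, we get $|\pi_k\Omega(\cO,\sigma_i)|\leq e^{d_i(I+4m\eta)}$. Now let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-ergodic}]
Take $C=\{0,1\}^\Nb$. A Borel injection $\phi:X\to C$ gives an equivariant Borel injection $x\mapsto(\phi(t^{-1}x))_{t\in G}$ of $X$ into $Y$. It preserves ergodic decompositions, and it preserves sofic measure entropy because that is a measure conjugacy invariant \cite{KerrLi}. So we may compute entropies by \eqref{E-symbolic}.

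(i) By homogeneity, $q=p_\Sigma$ satisfies \eqref{E-q}. Proposition \ref{P-count} and \eqref{E-dual} give
$$h^k_\Sigma(\mu)\leq\int h^k_\Sigma(\nu)\,d\tau(\nu)$$
for every $k$. The integrand is bounded above and takes no negative value other than $-\infty$. So if $h_{\Sigma,\mu}(X,G)\neq-\infty$, the integrand is almost everywhere nonnegative, and letting $k\to\infty$ proves the second assertion. Since $\mu(f)=\int\nu(f)\,d\tau(\nu)$, it follows that $h_{\Sigma,\mu}(X,G)+\mu(f)$ is at most the right side of \eqref{E-ergodic}. Combining this with \eqref{E-Chung} gives \eqref{E-ergodic}.

(ii) For any $\Sigma$, the function $q=\bar p$ satisfies \eqref{E-q}. Indeed, pass to a subsequence along which $|J_i|/d_i$ converges. If the limit is $0$ use \eqref{E-bound}, and otherwise use Lemma \ref{L-pieces}(ii). By Proposition \ref{P-count} and \eqref{E-dualmax}, $h^k_\Sigma(\mu)+\mu(f)$ is at most the right side in (ii), for all $k$, $\mu$ and $\Sigma$. Both inequalities in (ii) now follow from \eqref{E-Chung}.
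\end{proof}

\begin{remark}
Suppose that $\Sigma$ is homogeneous, the pressure is finite and $\mu$ attains the supremum in \eqref{E-Chung}. Then Theorem \ref{T-ergodic}(i) shows that almost every ergodic component of $\mu$ attains it too. So there is an ergodic equilibrium state whenever there is an equilibrium state.
\end{remark}

\section{Examples and a Converse}

Here we prove the three parts of Theorem \ref{T-scope}. The first is an extreme point argument, in the spirit of P\u aunescu's convex structure on sofic embeddings \cite{Paunescu}.

\begin{proof}[Proof of Theorem \ref{T-scope}(i)]
Enumerate the tests as $T_1,T_2,\dots$. Let $\cK\subset\prod_n[-c_{T_n},c_{T_n}]$ be the set of sequences $(\lim_iL(T_n,\sigma_i))_n$, where $\{\sigma_i\}$ runs over the sofic approximation sequences for which all these limits exist. Diagonal arguments show that $\cK$ is nonempty and closed. By compactness it has a lexicographically largest element $\ell$. Let $\Sigma$ realize $\ell$.

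Let $(J_i)$ be almost invariant. To prove \eqref{E-homogeneous} we may pass to a subsequence along which $|J_i|/d_i\to t$ and every $L(T_n,\sigma_i,J_i)$ converges. If $t\in\{0,1\}$, then \eqref{E-homogeneous} follows from \eqref{E-bound} and Lemma \ref{L-pieces}(i).

Suppose $0<t<1$. Applying Lemma \ref{L-pieces} to $J_i$ and its complement gives $\ell',\ell''\in\cK$ with
$$L(T_n,\sigma_i,J_i)\to t\ell'_n\qquad\mbox{and}\qquad\ell=t\ell'+(1-t)\ell''.$$
If $\ell'$ and $\ell''$ agree with $\ell$ before the $n$th place, then $\ell'_n,\ell''_n\leq\ell_n$ by maximality, which forces $\ell'_n=\ell''_n=\ell_n$. By induction $\ell'=\ell$, and \eqref{E-homogeneous} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-scope}(ii)]
Fix a test $T$, an almost invariant sequence $J_i\subset G/N_i$ and $m\in\Nb$. Put $t_i=|J_i|/d_i$ and abbreviate $L(T,\sigma_i,\cdot)$ to $L(\cdot)$. Right translations commute with $\sigma_i$. So $L(J_ig)=L(J_i)$ for all $g\in G/N_i$, and $J_ig$ is exactly as invariant as $J_i$.

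For independent uniform $g_1,\dots,g_m\in G/N_i$, the number $\theta(v)=\frac1m\sum_j1_{J_ig_j}(v)$ has mean $t_i$ and variance at most $1/m$. Hence for each $i$ we can choose the $g_j$ so that
$$\frac1{d_i}\sum_v|\theta(v)-t_i|\leq m^{-1/2}.$$
The sets $J_ig_j$ cut $G/N_i$ into $2^m$ cells $W$, some possibly empty. Each cell forms an almost invariant sequence in $i$, and $\theta$ has a constant value $\theta_W$ on it. By Lemma \ref{L-pieces}(i),
$$L(J_i)-t_iL(G/N_i)=\frac1m\sum_jL(J_ig_j)-t_iL(G/N_i)=\sum_W(\theta_W-t_i)L(W)+o(1).$$
By \eqref{E-bound}, the last sum has absolute value at most $c_Tm^{-1/2}$. Since $m$ is arbitrary, \eqref{E-homogeneous} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-scope}(iii)]
For a subshift $X\subset A^G$ we can take $Y=A^G$ and $k=1$ in the proof of Theorem \ref{T-ergodic}(i). Only tests with $|B|=1$ then occur. So weak homogeneity implies \eqref{E-ergodic} for all subshifts and all subsequences.

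Conversely, suppose that \eqref{E-homogeneous} fails for $(J_i)$ and a test $T$ with $|B|=1$, which we view as a function $\psi$ on $A^G$. Pass to a subsequence, still called $\Sigma$, along which
$$|J_i|/d_i\to t,\qquad L(T,\sigma_i)\to\ell,\qquad L(T,\sigma_i,J_i)\to\ell'\neq t\ell.$$
By Lemma \ref{L-pieces}(i) we may assume $\ell'>t\ell$, replacing $J_i$ by its complement if necessary.

Let $X$ be the subshift obtained by adding to $A^G$ a fixed point $*$, written with a new symbol. Put $f=\psi$ on $A^G$ and $f(*)=\ell$. An ergodic measure on $X$ is either $\delta_*$, which has entropy $0$, or is carried by $A^G$, in which case \eqref{E-dual} applies. So the right side of \eqref{E-ergodic} is at most $\ell$.

For $y\in A^{J_i}$, let $z\in A^{d_i}$ be an extension attaining the maximum in the definition of $L(T,\sigma_i,J_i)$. Put $\varphi_y(v)=z^v$ for $v\in J_i$ and $\varphi_y(v)=*$ otherwise. Given $F$ and $\delta$, all the maps $\varphi_y$ lie in $\map(\rho,F,\delta,\sigma_i)$ for large $i$, by \eqref{E-equivariant} and almost invariance. They are $\varepsilon$-separated for a fixed $\varepsilon>0$, and their total weight is
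$$\sum_y\exp\Big(\sum_vf(\varphi_y(v))\Big)=\exp\big(d_iL(T,\sigma_i,J_i)+\ell(d_i-|J_i|)\big).$$
Hence $P_\Sigma(f,X,G)\geq\ell'+(1-t)\ell>\ell$, and \eqref{E-ergodic} fails.
\end{proof}

\begin{remark}
The failure does occur. The free group on $a,b$ has a sofic approximation by bipartite Schreier graphs and another by graphs that stay far from bipartite \cite[Section 3.1.2]{BowenICM}. Form their disjoint union, using enough copies to make the two parts equal in size. Take $A=\{0,1\}$ and $\psi(y)=-R(1_{y_e=y_a}+1_{y_e=y_b})$ with $R$ large. Then $L$ is nonnegative on the first part and is eventually below $-1$ on the second. So the union is not weakly homogeneous.
\end{remark}

\section{Pressure and Rokhlin Entropy}

We now prove Theorem \ref{T-Rokhlin}. Throughout this section $G$ is free on a basis $S\supset\{a,b\}$ with $|S|=r$, and $B_n$ is the ball of radius $n$ about $e$. Unless stated otherwise, subtrees are taken in the Cayley tree with edges $\{g,gs\}$, $s\in S$.

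\subsection{Sofic entropy}

We use the theorem of Kechris \cite{Kechris} that the translation action of $G$ on its profinite completion $\widehat G$ weakly contains every probability measure preserving action. In the notation of Section 2 it says the following. For every $\mu\in M_G(Y)$ and every neighborhood $\cO$ of $\mu$, there is a finitely valued measurable $\phi:\widehat G\to C$ such that the law of $(\phi(t^{-1}\omega))_{t\in G}$ under Haar measure lies in $\cO$.

\begin{proof}[Proof of Theorem \ref{T-Rokhlin}(i)]
Take $C=K$, with the finite factors of $K$ as the $C_n$. After a change on a set of small measure, the function $\phi$ above factors through a finite quotient of $G$, and hence through $G/N_i$ for all large $i$. So $\Omega(\cO,\sigma_i)\neq\emptyset$ for all large $i$, and $h_{\Sigma,\mu}(X_K,G)\geq0$.

For the upper bound fix $k,M\in\Nb$ and $\delta>0$. The homomorphism ${\rm ht}:G\to\Zb/M\Zb$ that sends each $s\in S$ to $1$ factors through $G/N_i$ for large $i$. Let $\cO$ be the set of measures giving mass more than $1-\delta$ to the clopen set $\{x:\pi_kx_e=\pi_kx_a\cdot\pi_kx_b\}$. It contains $M_G(X_K)$.

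If $z\in\Omega(\cO,\sigma_i)$, then $y=\pi_kz$ satisfies $y(v)=y(a^{-1}v)y(b^{-1}v)$ outside a set $D$ with $|D|\leq\delta d_i$. The points $a^{-1}v$ and $b^{-1}v$ have height ${\rm ht}(v)-1$. So, by induction on the height, $y$ is determined by $D$ and the restriction of $y$ to $D\cup{\rm ht}^{-1}(0)$. Therefore
$$|\pi_k\Omega(\cO,\sigma_i)|\leq|\pi_kK|^{(\delta+1/M)d_i}\sum_{j\leq\delta d_i}\binom{d_i}{j}.$$
Letting $\delta\to0$ and $M\to\infty$ gives $h^k_\Sigma(\mu)\leq0$. The formula for the pressure follows from \eqref{E-Chung}.
\end{proof}

\subsection{The measure $m_K$}

Give $\Delta=\{(u,v,w)\in K^3:u=vw\}$ the law under which $v$ and $w$ are independent and Haar distributed. Any two coordinates are then independent, Haar distributed, and determine the third.

Define a $\Delta$-valued Markov chain $(c_g)_{g\in G}$ on the Cayley tree as follows. Sample $c_e$ from this law and move away from $e$. When crossing an edge $\{g,ga\}$, sample the new triple subject to $c_g(2)=c_{ga}(1)$. When crossing $\{g,gb\}$, sample it subject to $c_g(3)=c_{gb}(1)$. Across any other edge, sample it independently. All $c_g$ have the same law, and the joint law across an edge does not depend on the direction of crossing, so the chain is $G$-invariant. Let $m_K$ be the law of $(x_g)=(c_g(1))$. Then $c_g=(x_g,x_{ga},x_{gb})$, so $m_K\in M_G(X_K)$.

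We write $(su)(x)=u(s^{-1}x)$ for functions $u$ on $X_K$.

\begin{lemma}\label{L-gap}
The measure $m_K$ is mixing and essentially free. For every real valued $u\in L^1(m_K)$,
\begin{equation}\label{E-Poincare}
\|u-m_K(u)\|_1\leq4\big(\|au-u\|_1+\|bu-u\|_1\big).
\end{equation}
\end{lemma}

\begin{proof}
We first show that the restrictions of $c$ to two subtrees at distance at least $3$ are independent. Let $g_0,\dots,g_n$ be the geodesic between them. If it has an edge not labelled $a$ or $b$, independence is clear. Otherwise, the two sides of each of its edges are conditionally independent given the coordinate shared across that edge. So it suffices to find an interior vertex $g_j$ whose two edges use different, hence independent, coordinates of $c_{g_j}$. The two edges use the same coordinate only if $\{g_{j-1},g_{j+1}\}=\{g_ja^{-1},g_jb^{-1}\}$, and this cannot hold for both $j=1$ and $j=2$.

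Consequently, a mean zero function $u\in L^2$ of $(c_g)_{g\in B_n}$ is orthogonal to all but finitely many of its translates, and likewise for two such functions. These functions are dense in the space $L^2_0$ of mean zero functions, so the action is mixing. Each $g\neq e$ has infinite order and therefore acts as a mixing transformation of a nontrivial probability space. Its fixed point set is then null.

Let $\Pi=\frac14(a+a^{-1}+b+b^{-1})$. By Kesten's theorem \cite{Kesten}, the simple random walk on $\langle a,b\rangle$ has $j$-step transition probabilities at most $(\sqrt3/2)^j$. So $\langle\Pi^{2j}u,u\rangle=O((\sqrt3/2)^{2j})$ for $u$ as above, and the spectral measure of $u$ is carried by $[-\sqrt3/2,\sqrt3/2]$. By density, $\Pi$ has norm at most $\sqrt3/2$ on $L^2_0$. For a measurable set $E$ this gives
$$m_K(aE\triangle E)+m_K(bE\triangle E)=4\langle(1-\Pi)1_E,1_E\rangle\geq\tfrac12m_K(E)(1-m_K(E)).$$
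Apply this to the sets $\{u>t\}$ and integrate over $t\in\Rb$. We obtain
$$\|au-u\|_1+\|bu-u\|_1\geq\frac14\iint|u(x)-u(x')|\,dm_K\,dm_K\geq\frac14\|u-m_K(u)\|_1.\qedhere$$
\end{proof}

\subsection{The lower bound}

Write $K=K_1\times K'$, where $K_1$ is one of the finite factors and $K'$ may be trivial. Then $(X_K,m_K)$ is the product of the systems for $K_1$ and $K'$. Let $\cF$ be the invariant $\sigma$-algebra of the second factor. In this subsection \emph{all entropies $H$ and mutual informations $I$ are conditioned on $\cF$}, and all partitions are countable with finite Shannon entropy.

Let $\xi_g$ be the partition according to the $K_1$-component of $x_g$, so that $s\xi_g=\xi_{sg}$. Put $\alpha=\xi_e\vee\xi_a\vee\xi_b$, and $\alpha^E=\bigvee_{g\in E}g\alpha$ for finite $E\subset G$. Bowen's functional is
$$\Phi(Q)=(1-2r)H(Q)+\sum_{s\in S}H(Q\vee sQ)=H(Q)-\sum_{s\in S}I(Q;sQ).$$
The next lemma is a case of results in \cite{BowenF,BowenMarkov}. We include its proof.

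\begin{lemma}\label{L-Bowen}
Let $Q$ be a partition.
\begin{enumerate}
\item[(i)] If $R$ is coarser than $Q$ and $t\in S\cup S^{-1}$, then $\Phi(Q\vee tR)\leq\Phi(Q)$.
\item[(ii)] $\Phi(\alpha\vee Q)\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $t=s^{\pm1}$ and $Q'=Q\vee tR$. We have
$$\Phi(Q)=H(tQ|Q)-\sum_{s'\in S\setminus\{s\}}I(Q;s'Q),$$
and the mutual informations can only increase when $Q$ is refined. Also
$$H(tQ'|Q')\leq H(tQ|Q\vee tR)+H(t^2R|tQ)=H(tQ|Q\vee tR)+H(tR|Q)=H(tQ|Q).$$

(ii) We first show that $\Phi(\alpha^{B_n})=0$ for $n\geq1$. If $E$ is a finite subtree with $n_a$ edges labelled $a$ and $n_b$ edges labelled $b$, the construction of the chain gives
$$H(\alpha^E)=(2|E|-n_a-n_b)\log|K_1|.$$
For $t\in\{a,b\}$, the $t$-edges $\{g,gt\}$ of $B_n$ are indexed by $g\in E_t=B_n\cap B_nt^{-1}$. Those of $B_n\cup sB_n$ are indexed by $E_t\cup sE_t$, because $B_n$ and $sB_n$ are intersecting subtrees. Hence
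$$\Phi(\alpha^{B_n})=\big(2\chi(B_n)-\chi(E_a)-\chi(E_b)\big)\log|K_1|,$$
where
$$\chi(E)=(1-2r)|E|+\sum_{s\in S}|E\cup sE|=|E|-\sum_{s\in S}|E\cap sE|.$$
This is the Euler characteristic of $E$ in the left Cayley tree, whose edges are $\{g,sg\}$. There $B_n$ is a ball and $E_t$ is a nonempty intersection of two balls. So all three values of $\chi$ equal $1$, and $\Phi(\alpha^{B_n})=0$.

Now let $\beta=\alpha\vee Q$. Joining the partitions $g\alpha$ to $\beta$ one at a time, in order of word length, is a sequence of moves as in (i). Therefore
$$\Phi(\beta)\geq\Phi(\beta\vee\alpha^{B_n})\geq\Phi(\alpha^{B_n})-(2r-1)H(\beta|\alpha^{B_n}).$$
The last term tends to $0$, since the translates of $\alpha$ together with $\cF$ generate the whole $\sigma$-algebra.
\end{proof}

The following lemma is the main step. It says that a partition with small $\Phi$ leaves nearly the same amount of uncertainty about $\xi_e$ at most points. Recall that the information function of a finite partition, given a $\sigma$-algebra, is minus the logarithm of the conditional probability of the atom that contains the point.

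\begin{lemma}\label{L-flat}
Suppose that $\Phi(Q)\leq\varepsilon$, where $\varepsilon\geq0$. Put $\gamma=\varepsilon+2\sqrt{2\varepsilon}$ and $h=H(\xi_e|Q)$. Let $\iota_e,\iota_a,\iota_b,\iota$ be the information functions of $\xi_e,\xi_a,\xi_b,\alpha$ given $Q\vee\cF$. Then
$$\|\iota_e-h\|_1\leq32\gamma,\quad\|\iota_a-h\|_1\leq34\gamma,\quad\|\iota_b-h\|_1\leq34\gamma,\quad\|\iota-2h\|_1\leq67\gamma.$$
\end{lemma}

\begin{proof}
Put $w=H(\alpha|Q)$, $h_t=H(\xi_t|Q)$ for $t\in\{e,a,b\}$, and $k_s=H(\xi_s|Q\vee sQ)$ for $s\in\{a,b\}$. By Lemma \ref{L-Bowen}(ii),
$$-\varepsilon\leq\Phi(\alpha\vee Q)-\Phi(Q)=(1-2r)w+\sum_{s\in S}H(\alpha\vee s\alpha|Q\vee sQ).$$
For $s\notin\{a,b\}$ the summand is at most $2w$. For $s\in\{a,b\}$, both $\alpha$ and $s\alpha$ refine $\xi_s$, so the summand is at most
$$k_s+H(\alpha|\xi_s\vee Q)+H(s\alpha|\xi_s\vee sQ)=k_s+(w-h_s)+(w-h_e).$$
Hence $\Theta=2h_e+h_a+h_b-w-k_a-k_b$ satisfies $\Theta\leq\varepsilon$. We can write $\Theta$ in three ways:
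\begin{align*}
\Theta&=(h_a+h_b-w)+(h_e-k_a)+(h_e-k_b)\\
&=(h_e+h_b-w)+(h_a-k_a)+(h_e-k_b)\\
&=(h_e+h_a-w)+(h_e-k_a)+(h_b-k_b).
\end{align*}
Each expression in parentheses is a conditional mutual information. Indeed, any two of $\xi_e,\xi_a,\xi_b$ generate $\alpha$, so $h_t+h_{t'}-w=I(\xi_t;\xi_{t'}|Q)$. Also $h_s-k_s=I(\xi_s;sQ|Q)$ and $h_e-k_s=I(\xi_s;Q|sQ)$. So all these expressions lie in $[0,\varepsilon]$.

Let $\kappa_s$ be the information function of $\xi_s$ given $Q\vee sQ\vee\cF$. Note that $s\iota_e$ is the information function of $\xi_s$ given $sQ\vee\cF$. The expressions above are the integrals of the functions
$$\iota_t+\iota_{t'}-\iota\quad(t\neq t'),\qquad\iota_s-\kappa_s,\qquad s\iota_e-\kappa_s.$$
For each such function $u$, the quantity $e^{-u}$ is a ratio of two conditional probability distributions whose denominator is the true one. So $\int e^{-u}\leq1$. Since $e^{-u}-1+u\geq u_-^2/2$, where $u_-=\max(-u,0)$, we get $\int u_-^2\leq2\varepsilon$. This yields the Pinsker-type bound
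$$\|u\|_1=\int u+2\int u_-\leq\gamma.$$

Subtracting two functions of the first kind gives $\|\iota_s-\iota_e\|_1\leq2\gamma$ for $s\in\{a,b\}$. Then
$$\|s\iota_e-\iota_e\|_1\leq\|s\iota_e-\kappa_s\|_1+\|\kappa_s-\iota_s\|_1+\|\iota_s-\iota_e\|_1\leq4\gamma.$$
By \eqref{E-Poincare}, $\|\iota_e-h\|_1\leq32\gamma$, and so $\|\iota_s-h\|_1\leq34\gamma$. Finally, $\|\iota-2h\|_1\leq\gamma+32\gamma+34\gamma$, because $\|\iota_e+\iota_a-\iota\|_1\leq\gamma$.
\end{proof}

\begin{lemma}\label{L-sweep}
Suppose that $(X_K,m_K)$ has a generating partition $P$ with Shannon entropy $\varepsilon<\infty$. Then for every $h^*\in(0,\log|K_1|]$ there is a partition $Q$ with $\Phi(Q)\leq\varepsilon$ and $|H(\xi_e|Q)-h^*|\leq\varepsilon$.
\end{lemma}

\begin{proof}
List $G$ as $g_1=e,g_2,\dots$ in order of word length. Let $Q_0$ be trivial and $Q_n=g_1P\vee\dots\vee g_nP$. Then $\Phi(Q_0)=0$, and Lemma \ref{L-Bowen}(i) gives $\Phi(Q_n)\leq\Phi(P)\leq\varepsilon$ for $n\geq1$. The sequence $H(\xi_e|Q_n)$ starts at $\log|K_1|$ and decreases to $0$, since $P$ is generating. Each step is at most $H(g_nP)\leq\varepsilon$. So some term is within $\varepsilon$ of $h^*$.
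\end{proof}

\begin{proof}[Proof of Theorem \ref{T-Rokhlin}(ii)]
Mixing and freeness were proved in Lemma \ref{L-gap}. Let $P$ be a generating partition with Shannon entropy $\varepsilon<\infty$. Lemmas \ref{L-sweep} and \ref{L-flat}, with $h^*=\frac12\log2$, give $\|\iota_e-\frac12\log2\|_1\leq33\gamma$.

On the event $|\iota_e-\frac12\log2|<\frac14\log2$, the atom of $\xi_e$ containing the point has conditional probability between $2^{-3/4}$ and $2^{-1/4}$. As $2^{-3/4}>1/2$, at most one atom has this property for each value of the conditioning. So the event has measure at most $2^{-1/4}$, and
$$33\gamma\geq(1-2^{-1/4})\cdot\tfrac14\log2>\tfrac1{40}.$$
If $\varepsilon<10^{-8}$, then $33\gamma<1/100$, a contradiction.
\end{proof}

For the last part we use Gowers's estimate for quasirandom groups \cite[Section 3]{Gowers}. Suppose that every nontrivial irreducible complex representation of $K_1$ has dimension at least $D$. Then for $A_e,A_a,A_b\subset K_1$, the number of solutions of $u=vw$ in $A_e\times A_a\times A_b$ is at most
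\begin{equation}\label{E-Gowers}
\frac{|A_e||A_a||A_b|}{|K_1|}+\Big(\frac{|A_e||A_a||A_b||K_1|}{D}\Big)^{1/2}.
\end{equation}
By a theorem of Frobenius, one can take $D=(p-1)/2$ for $K_1=SL_2({\mathbb F}_p)$.

\begin{proof}[Proof of Theorem \ref{T-Rokhlin}(iii)]
Suppose that there is a generating partition with Shannon entropy $\varepsilon<\infty$. Put $\Lambda=334\gamma$, with $\gamma$ as in Lemma \ref{L-flat}. Fix a prime $p\geq5$ and take $K_1=SL_2({\mathbb F}_p)$. Apply Lemma \ref{L-sweep} with $h^*=\log|K_1|-\frac13\log D$, and let $h=H(\xi_e|Q)$.

The four norms in Lemma \ref{L-flat} add up to at most $167\gamma$. By Markov's inequality, the event that $|\iota_t-h|\leq\Lambda$ for all $t\in\{e,a,b\}$ and $|\iota-2h|\leq\Lambda$ has measure at least $1/2$. Fix a value of the conditioning on $Q\vee\cF$ at which this event has conditional probability at least $1/2$.

Let $A_t\subset K_1$ be the set of values of $\xi_t$ with conditional probability at least $e^{-h-\Lambda}$, so that $|A_t|\leq e^{h+\Lambda}$. The event consists of solutions of $u=vw$ in $A_e\times A_a\times A_b$, each of conditional probability at most $e^{-2h+\Lambda}$. Put $\theta=e^h/|K_1|$, which is within a factor $e^\varepsilon$ of $D^{-1/3}$. Then \eqref{E-Gowers} gives
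$$\frac12\leq e^{4\Lambda}\big(\theta+(\theta D)^{-1/2}\big)\leq2e^{4\Lambda+\varepsilon}D^{-1/3}.$$
Since $\varepsilon$ and $\Lambda$ do not depend on $p$, this is false for large $p$.
\end{proof}

\begin{remark}
Let $K$ be finite, and let $G_M$ be the kernel of ${\rm ht}:G\to\Zb/M\Zb$. The coordinates $x_g$, $g\in G_M$, determine $x\in X_K$. So the Rokhlin entropy of the action of $G_M$ is at most $\log|K|$, which is less than $[G:G_M]\,\rok(m_K)$ for large $M$. Similarly, $X_K\times\widehat G$ has Rokhlin entropy at most $\frac1M\log|K|$ relative to $\widehat G$ for every $M$, and hence relative Rokhlin entropy $0$. Thus the subgroup formula and the product formula conjectured in \cite[Section 1]{Seward} are both false.
\end{remark}

Theorem \ref{T-scope}(iii) is an exact criterion only for subshifts, and the proof of Theorem \ref{T-Rokhlin} depends on the tree structure of $G$. This leaves the following questions.

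\begin{question}
Does weak homogeneity imply \eqref{E-ergodic} for all actions on compact metrizable spaces?
\end{question}

\begin{question}
Does every nonamenable sofic group have a free ergodic action and a sofic approximation sequence $\Sigma$ with $0\leq h_{\Sigma,\mu}<\rok(\mu)$?
\end{question}

We also do not know whether $m_K$ has positive sofic entropy for some other choice of $\Sigma$. If it does, it would be a measure with two different nonnegative sofic entropies, as asked for in \cite[Remark 2]{ABL}.

\end{document}
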